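\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\CS}{\mathcal{CS}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PSO}{\mathrm{PSO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\HSpin}{\mathrm{HSpin}}
\newcommand{\et}{\mathrm{et}}
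\newcommand{\eps}{\epsilon}

\title{Sharp denominators for the Chern-Simons invariants\\ of doubled compression bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every compact connected Lie group $G$ and every level $q\in H^4(BG;\Z)$, we show that the Chern-Simons critical values of doubles of compression bodies form a cyclic group, whose order is the order of $q$ modulo Chern classes of representations. We list the values on each doubled bundle, and prove that these doubles are the only closed 3-manifolds on which all flat $\SU(n)$-connections have zero invariant. As an application, the degree three unramified cohomology of the classifying space of every connected complex reductive group vanishes.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a compact, connected Lie group and $P\to Y$ a principal $G$-bundle over a closed, oriented 3-manifold. Each class $q\in H^4(BG;\Z)$, called a \emph{level}, determines a Chern-Simons function
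$$\CS_q:\mathcal{A}(P)\longrightarrow \R/\Z$$
on the space of connections. We refer to its values at flat connections as \emph{critical values}. They are known for several families of manifolds and groups; see, for instance, \cite{KK}, \cite{BFM}, \cite{AH}.

This paper concerns the double $Y=\overline H\cup_{\partial H}H$ of a \emph{compression body} $H$. Thus $H$ is connected and oriented, and is obtained from $[0,1]\times\Sigma_-$ and some 3-balls by attaching 1-handles away from $\{0\}\times\Sigma_-$. The closed surface $\Sigma_-$ may be empty or disconnected. Duncan \cite[Theorem 1.1]{Du}, building on Wehrheim \cite{We}, bounded the denominators of the critical values of such a $Y$. He assumes that $P$ is the double of a bundle on $H$, and works at the level
\begin{equation}\label{kappa}
\kappa=c_1(\rho_0)^2-2c_2(\rho_0)
\end{equation}
of a faithful unitary representation $\rho_0$. His theorem says that the critical values, measured from a flat reference connection, are multiples of $1/N_G$. Here $N_G=\mathrm{lcm}(1,\dots,n_G)$, and $n_G$ is the largest number of components of a centralizer in $G$.

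We find the optimal denominator, for all levels and all bundles. Let
$$\Ch(G)\subseteq H^4(BG;\Z)$$
be the subgroup generated by the classes $c_2(V)$ of unitary representations $V$ of $G$. By the Whitney formula it contains all products $c_1(V)c_1(V')$.

\begin{theorem}\label{main}
Let $G$ be a compact, connected Lie group and $q\in H^4(BG;\Z)$. Then $q$ has finite order $N$ in $H^4(BG;\Z)/\Ch(G)$. As $Y$ ranges over the doubles of compression bodies and $P$ over all $G$-bundles on $Y$, the set of critical values of $\CS_q$ is exactly $\frac1N\Z/\Z$.
\end{theorem}

The number $N$ is explicit: Proposition \ref{key} describes $\Ch(G)$ for every $G$ by divisibility and parity conditions. If $G$ is simple and simply connected and $q$ is a generator, then $N$ is $1$ in types $A$ and $C$, and is $2$ for $\Spin(n)$, $n\ge7$. It is $2,6,6,12,60$ for $G_2,F_4,E_6,E_7,E_8$. Since $\kappa\in\Ch(G)$, the constant $N_G$ can always be removed from Duncan's theorem.

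\begin{corollary}\label{one}
Let $P$ be any $G$-bundle on the double of a compression body. At the level \eqref{kappa}, the real-valued Chern-Simons functional based at a flat connection has integer critical values. They are even if $\rho_0$ has trivial determinant.
\end{corollary}

In \cite{Du} integrality is obtained for $\SU(2)$, and otherwise under an extra hypothesis on $P|_{\Sigma_-}$. By \cite[Corollary 1.4]{Du}, it follows that the finite-energy instantons considered there have integer energy whenever $H$ is a compression body.

For doubled bundles we can list the critical values one manifold at a time. Fix a maximal torus with Lie algebra $\ft$, and set $\Lambda=\ker(\exp|_\ft)$. A level is a Weyl-invariant quadratic form $q:\Lambda\to\Z$, with bilinear form $B(x,y)=q(x+y)-q(x)-q(y)$. For a torsion element $\delta$ of $\pi_1(G)=\Lambda/(\text{coroot lattice})$, put
$$\mathcal V_q(\delta)=\{B(v,\lambda) \bmod \Z\},$$
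where $v$ runs over the vertices of the fundamental alcove of $[G,G]$, and $\lambda\in\Lambda$ runs over the representatives of $\delta$.

\begin{theorem}\label{values}
Suppose $P\to \overline H\cup_{\partial H}H$ is the double of a bundle on $H$ and admits a flat connection. Let $\Sigma_1,\dots,\Sigma_s$ be the components of $\Sigma_-$ of positive genus, and let $\delta_j\in\pi_1(G)$ classify $P|_{\Sigma_j}$. Then each $\delta_j$ is torsion, and the set of critical values of $\CS_q$ on $P$ is the sumset
$$\mathcal V_q(\delta_1)+\dots+\mathcal V_q(\delta_s),$$
understood as $\{0\}$ when $s=0$.
\end{theorem}

For example, take $G=E_8$ and $q$ a generator. When $s=1$ the critical values are the fractions with denominator at most $6$. When $s\ge3$ they are all the multiples of $1/60$.

The class of manifolds in Corollary \ref{one} cannot be enlarged. Let $S(Y)\subseteq\R/\Z$ be the set of values of $\CS_{c_2}$ at flat $\SU(n)$-connections on $Y$, with $n$ arbitrary.

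\begin{theorem}\label{converse}
Let $Y$ be a closed, connected, oriented 3-manifold.
\begin{itemize}
\item[(i)] $S(Y)=\{0\}$ if and only if $Y$ is the double of a compression body.
\item[(ii)] If every prime summand of $Y$ is finitely covered by $S^3$ or by a product $S^1\times\Sigma$, then $S(Y)$ is finite. Otherwise $S(Y)\supseteq\Q/\Z$.
\end{itemize}
\end{theorem}

The proof uses geometrization and the virtual torsion theorems of Sun \cite{Su} and Chu--Groves \cite{CG}. We do not address whether $S(Y)$ can contain an irrational number; for $\SU(2)$ this is a well-known open problem, see \cite{MNT}.

\medskip

The closest earlier work on the critical values is that of Borel, Friedman and Morgan \cite{BFM}, who computed them on the 3-torus for simple $G$. Andersen and Himpel \cite{AH} treat finite order mapping tori for simple, simply connected $G$. The 3-torus does not suffice for Theorem \ref{main}. In fact, Remark \ref{genus} shows that no bound on the genus of $\Sigma_-$ works for all $G$.

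That Chern classes give zero on a double is elementary. The substance of Theorem \ref{main} is that no other level does. To prove this we construct flat connections on $S^1\times\Sigma$ whose holonomy along $S^1$ has a centralizer with finite center. These are the quasi-isolated elements of \cite{Bon}. We compute the invariants from a path of flat connections, in the manner of Kirk and Klassen \cite{KK}.

The group $H^4(BG;\Z)/\Ch(G)$ also appears in Galois cohomology, where it classifies the degree three invariants of the complexification of $G$ \cite{GMS}, \cite{Me1}. The subgroup $\Ch(G)$ is denoted $\mathrm{Dec}(G)$ there. It has been computed for simple groups and for many products of groups of a single type \cite{GMS}, \cite{Me1}, \cite{Me3}, \cite{Ba1}, \cite{Ba2}, and the representations we use in Section \ref{proofmain} are of the kind used in those papers. Our proof has the following consequence.

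\begin{corollary}\label{unram}
Let $\mathbf G$ be a connected reductive group over $\C$, and let $V$ be a generically free representation. Then the unramified cohomology group $H^3_{\mathrm{nr}}(\C(V)^{\mathbf G}/\C,\Q/\Z)$ is zero.
\end{corollary}

A nonzero class would have shown that $\C(V)^{\mathbf G}$ is not stably rational. Merkurjev \cite{Me2} proved the vanishing at odd primes, and at all primes when $[\mathbf G,\mathbf G]$ is simple. Merkurjev and Baek then treated Dynkin diagrams whose components all have the same classical type, are all exceptional, or form copies of $D_6\times A_1$; see \cite{Ba1}, \cite{Ba2} and the history given there. To our knowledge, the 2-primary part was open for general mixed diagrams.

\section{Background}

Throughout, $\Sigma$ is a closed, connected, oriented surface. We write $T\subseteq G$ for the maximal torus, $W$ for the Weyl group, $G'=[G,G]$, and $\ft'\subseteq\ft$ for the span of the coroots. Roots and weights are linear forms on $\ft$, normalized so that the characters of $T$ are the forms that are integral on $\Lambda$.

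\subsection{Levels and Chern classes}\label{levels}

Restriction to $T$ identifies $H^4(BG;\Z)$ with the group of $W$-invariant quadratic forms $\Lambda\to\Z$ \cite[Theorem 6]{He}. Invariance under the reflection in a root $\alpha$ gives
\begin{equation}\label{refl}
B(y,\alpha^\vee)=q(\alpha^\vee)\,\alpha(y),\qquad y\in\ft .
\end{equation}

\begin{lemma}\label{reduce}
A level $q$ lies in $\Ch(G)$ if and only if $q|_{G'}$ lies in $\Ch(G')$.
\end{lemma}

\begin{proof}
One direction is clear. Every irreducible representation of $G'$ extends to $G$: extend its central character from $G'\cap Z(G)^0$ to the torus $Z(G)^0$. So for the other direction we may subtract an element of $\Ch(G)$ and assume $q|_{G'}=0$. By \eqref{refl}, $q$ then descends to an integral quadratic form on $\Lambda/(\Lambda\cap\ft')$, which is the lattice of the torus $G/G'$. Such a form is a sum of products of two characters, and so lies in $\Ch(G)$.
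\end{proof}

Write $G'=(G_1\times\dots\times G_l)/C$. Here $G_i$ is simple and simply connected with center $Z_i$, and $C\subseteq\prod Z_i$. The centers are written additively. For a subgroup $K\subseteq C$, let $K_i$ denote its projection to $Z_i$. Let $q_i$ be the level of $G_i$ that equals $1$ on short coroots. Its bilinear form $\langle\cdot,\cdot\rangle$ identifies $\ft_i$ with its dual. Every level restricts to $G'$ as
$$q|_{G'}=\sum_i k_iq_i,\qquad k_i\in\Z .$$

The \emph{index} of a virtual representation $U$ of $G_i$ is defined by $-c_2(U)=\ind(U)\,q_i$. It is additive. The Adams operation $\psi^k$ multiplies all weights by $k$, so it preserves the dimension and multiplies the index by $k^2$. If $U'$ is a virtual representation of another factor $G_j$, then
\begin{equation}\label{tensor}
-c_2(U\otimes U')=\dim(U')\,\ind(U)\,q_i+\dim(U)\,\ind(U')\,q_j .
\end{equation}

We need two facts about the fundamental alcove of $G_i$; see \cite[Ch.~VI, \S2]{Bou}. First, it is the simplex with vertices $0$ and $\varpi_j/g_j$, where the $\varpi_j$ are the fundamental weights and the $g_j$ are the comarks. We number the weights as in \cite{Bou}. Second, each $z\in Z_i$ equals $\exp(v_z)$ for a unique vertex $v_z$. There is $w_z\in W$ such that the map $y\mapsto w_zy+v_z$ preserves the alcove and sends $v_{z'}$ to $v_{z+z'}$ for all $z'\in Z_i$.

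\subsection{The Chern-Simons function}\label{csfunction}

We take $\CS_q(a)$ to be the Cheeger-Simons character \cite{CS} of the connection $a$, evaluated on $[Y]$. It is additive in $q$ and under disjoint unions, and natural under extension of the structure group. It satisfies $\CS_q(f^*a)=\deg(f)\,\CS_q(a)$. If $A$ is a connection on a compact oriented 4-manifold $X$, then
\begin{equation}\label{stokes}
\CS_q(A|_{\partial X})=\int_X q(F_A)\pmod\Z,
\end{equation}
where $q(F_A)$ is the Chern-Weil form. Hence $\CS_q$ is constant along paths of flat connections. Also, the real-valued functional based at a connection $a_0$, which is the one used in \cite{Du}, reduces modulo $\Z$ to $\CS_q-\CS_q(a_0)$.

Since $G$ is connected and $\pi_2(G)=0$, bundles on $Y$ are classified by $H^2(Y;\pi_1G)$. A flat connection on $Y_1\# Y_2$ gives flat connections on $Y_1$ and $Y_2$, and any such pair arises in this way. The three connections extend flatly over the standard cobordism from $Y_1\sqcup Y_2$ to $Y_1\# Y_2$. So critical values add under connected sum.

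Doubling turns each component $[0,1]\times\Sigma$ of $[0,1]\times\Sigma_-$ into $S^1\times\Sigma$, and each ball into $S^3$. Each 1-handle then performs a connected sum, either between two pieces or with $S^1\times S^2$. Therefore
\begin{equation}\label{decomp}
\overline H\cup_{\partial H}H\;\cong\;\Big(\mathop{\#}_{\Sigma\subseteq\Sigma_-}S^1\times\Sigma\Big)\ \#\ t\,(S^1\times S^2)
\end{equation}
for some $t\geq0$. Conversely, every connected sum of products $S^1\times\Sigma$ arises in this way, the empty sum being $S^3$. A doubled bundle restricts on the summand $S^1\times\Sigma$ to the pullback of $P|_\Sigma$. It is trivial on the last $t$ summands, whose spheres are doubles of disks in $H$.

\section{Chern-Simons values and applications}

By \eqref{decomp} the basic case is $Y=S^1\times\Sigma$, which we study in Section \ref{products}. The remaining subsections prove the results of the introduction.

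\subsection{Flat connections on $S^1\times\Sigma$}\label{products}

Fix $x\in\ft$, put $h=\exp x$, and let $G_h$ be the centralizer of $h$. Suppose $\beta$ is a connection on a $G_h$-bundle $E\to M$. Pull it back to $[0,1]\times M$, glue the ends using the central element $h$, and extend the structure group. This gives a $G$-connection $\beta^h$ on $S^1\times M$. Up to gauge equivalence, every flat connection on $S^1\times\Sigma$ is $\beta^h$ for some $x$ and some flat $\beta$.

\begin{lemma}\label{bordism}
When $M$ is a closed oriented surface, $\CS_q(\beta^h)$ depends only on the oriented bordism class of the $G_h$-bundle $E$. If $E$ is induced from a $T$-bundle of degree $\lambda\in\Lambda$, then $\CS_q(\beta^h)=B(x,\lambda)$.
\end{lemma}

\begin{proof}
Given a bordism $M'$, extend the connections over it. The resulting connection on $S^1\times M'$ is locally pulled back from the 3-manifold $M'$. Its Chern-Weil 4-form therefore vanishes, and \eqref{stokes} gives the first claim.

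For the second we may take $\beta$ to be a $T$-connection. We fix sign conventions so that $\beta^h$ is gauge equivalent to $\beta+x\,d\theta$, with $\theta\in\R/\Z$, and $\int_M F_\beta=\lambda$. Extend $d\theta$ to a 1-form $\tau$ on the disk. The connection $\beta+x\tau$ on $D^2\times M$ has Chern-Weil form $d\tau\wedge B(x,F_\beta)$, whose integral is $B(x,\lambda)$.
\end{proof}

The next lemma supplies all the flat connections that we need.

\begin{lemma}\label{construct}
Suppose $w_1,\dots,w_g\in W$ fix $h=\exp x$, and $\lambda\in\Lambda$ lies in $\sum_j(w_j-1)\ft$. Let $\Sigma$ have genus $g$. Then there is a flat connection $a$ on $S^1\times\Sigma$ with $\CS_q(a)=B(x,\lambda)$. Moreover:
\begin{itemize}
\item[(i)] if $h$ has finite order, $a$ can be chosen with finite holonomy group;
\item[(ii)] if each $w_j$ has a representative in the identity component $G_h^0$, then $a$ can be chosen on the pullback of the bundle on $\Sigma$ classified by $[\lambda]\in\pi_1(G)$.
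\end{itemize}
\end{lemma}

\begin{proof}
Write $\lambda=\sum_j(w_j-1)y_j$ with $y_j\in\Lambda\otimes\Q$. Choose $n_j$ in the normalizer of $T$ representing $w_j$. Then $n_j\in G_h$. Let $D\subset\Sigma$ be an open disk. The group $\pi_1(\Sigma\setminus D)$ is free on generators $A_j,B_j$, and the boundary loop is $\prod_j[A_j,B_j]$. For $t\in[0,1]$ define a homomorphism $\rho_t$ from this group to $G_h$ by
$$\rho_t(A_j)=n_j,\qquad \rho_t(B_j)=\exp(ty_j).$$
It sends the boundary loop to $\prod_j\exp(t(w_j-1)y_j)=\exp(t\lambda)$. So $\rho_0$ and $\rho_1$ define flat $G_h$-bundles $E_0$ and $E_1$ on $\Sigma$.

The family $\rho_t$ defines a $G_h$-bundle on $[0,1]\times(\Sigma\setminus D)$. On $[0,1]\times\partial D$ this is a $T$-bundle, of degree $\pm\lambda$ relative to the flat trivializations at the two ends. Cap off these ends. We obtain a bordism from $E_1$ to the disjoint union of $E_0$ and a $T$-bundle of degree $\pm\lambda$ on $S^2$. Running the construction with $-\lambda$ if necessary, we may take the sign to be $+$. The bundle $E_0$ is null-bordant, since it extends over the handlebody in which the $B_j$ bound disks. Let $\beta$ be the flat connection on $E_1$. By Lemma \ref{bordism}, $a=\beta^h$ has the required invariant.

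For (i), choose the $n_j$ in a finite subgroup of the normalizer that surjects onto $W$, such as the Tits group. This subgroup and finitely many torsion points of $T$ generate a finite group.

For (ii), choose $n_j\in G_h^0$, so that all the bundles above are $G_h^0$-bundles. A bundle on $\Sigma$ with connected structure group is determined by its bordism class. Hence $E_1$ is induced from the $T$-bundle of degree $\lambda$. Since $h$ can be joined to the identity in $T$, the bundle underlying $a$ is as claimed.
\end{proof}

\begin{lemma}\label{chern}
If $q\in\Ch(G)$, then $\CS_q$ vanishes at every flat connection on $S^1\times\Sigma$.
\end{lemma}

\begin{proof}
By naturality we may assume $G=\U(n)$. The holonomy consists of an element $h$ and a representation $\rho$ of $\pi_1(\Sigma)$ commuting with it. Write $h=\exp\xi$, with $\xi$ scalar on each eigenspace of $h$. Then $(\exp t\xi,\rho)$ is a path of flat connections. At $t=0$ the connection is pulled back from $\Sigma$, so it extends flatly over $D^2\times\Sigma$.
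\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

We attach an integer $d_i$ to each quotient $G_i/C_i$, as in the table below. The half-spin quotients of $\Spin(8)$ are identified with $\SO(8)$ by triality. The last column lists some virtual representations of $G_i/C_i$ with their indices, which follow from the standard tables of Dynkin indices. Here $V$ is the standard representation, or the smallest nontrivial one for an exceptional group.

\begin{center}
\begin{tabular}{l|c|l}
$G_i/C_i$ & $d_i$ & indices\\ \hline
$\SU(n)/\mu_m$ & $m$ & $\psi^mV$: $m^2$;\quad $\Ad$: $2n$\\
$\Sp(n)$, $n\ge2$ & $1$ & $V$: $1$\\
$\PSp(n)$, $n\ge2$ & $2$ & $\psi^2V$: $4$;\quad $\Ad$: $2n+2$\\
$\Spin(n)$, $\SO(n)$, $n\ge7$ & $2$ & $V$: $2$\\
$\PSO(2n)$, $n\ge4$;\ \ $\HSpin(2n)$, $n\ge6$ even & $4$ & $\psi^2V$: $8$;\quad $\Ad$: $4n-4$\\
$G_2$ & $2$ & $V$: $2$\\
$F_4$ & $6$ & $V$: $6$\\
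$E_6$, $E_6/\mu_3$ & $6$ & $\psi^3V$: $54$;\quad $\Ad$: $24$\\
$E_7$, $E_7/\mu_2$ & $12$ & $\psi^2V$: $48$;\quad $\Ad$: $36$\\
$E_8$ & $60$ & $\Ad$: $60$
\end{tabular}
\end{center}

Call $i$ \emph{special} if $G_i/C_i$ is one of
$$\SU(n)/\mu_m\ \ (m\text{ even},\ n/m\text{ odd}),\qquad \PSp(n)\ \ (n\text{ odd}),\qquad \PSO(2n)\ \ (n\text{ odd}).$$
In these cases $Z_i$ is cyclic, $C_i$ has odd index in $Z_i$, and $|C_i|=d_i$ is even. So $C_i$ has a unique character of order two. We denote its pullback to $C$ by $\eps_i:C\to\frac12\Z/\Z$.

\begin{proposition}\label{key}
Let $q$ be a level of $G$, with $q|_{G'}=\sum k_iq_i$. The following are equivalent.
\begin{itemize}
\item[(a)] $q\in\Ch(G)$.
\item[(b)] For every $\Sigma$, the function $\CS_q$ vanishes at all flat connections on $S^1\times\Sigma$ with finite holonomy group.
\item[(c)] Each $k_i$ is divisible by $d_i$. Moreover, for each character $\eps$ of $C$ of order two, the sum of $k_i/d_i$ over the special $i$ with $\eps_i=\eps$ is even.
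\end{itemize}
\end{proposition}

We first construct the Chern classes that condition (c) calls for.

\begin{lemma}\label{reps}
The group $\Ch(G')$ contains
\begin{itemize}
\item[(i)] $d_iq_i$ if $i$ is not special, and $2d_iq_i$ if $i$ is special;
\item[(ii)] $d_iq_i+d_jq_j$ if $i\ne j$ are special and $\eps_i=\eps_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\nu_p$ denote the $p$-adic valuation. We begin with a computation for $\SU(n)$. Suppose $p$ is prime and $p^{t+1}$ divides $n$. The integer $e=\binom{n-1}{p^t-1}=\prod_{0<j<p^t}(n-j)/j$ is prime to $p$. The representation $\bigwedge^{p^t}V$ has dimension $ne/p^t$ and index $\binom{n-2}{p^t-1}=e(n-p^t)/(n-1)$. Hence
\begin{equation}\label{wedge}
\nu_p\big(\dim\textstyle\bigwedge^{p^t}V\big)=\nu_p(n)-t,\qquad \nu_p\big(\ind\bigwedge^{p^t}V\big)=t .
\end{equation}

(i) Representations of $G_i/C_i$ pull back to $G'$. So it suffices to show that the greatest common divisor of their indices divides $d_i$, or $2d_i$ if $i$ is special. Outside the first row this can be read from the table.

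For $\SU(n)/\mu_m$, fix a prime $p$ and let $s=\nu_p(m)$. If $s=0$, the index of $\psi^mV$ is prime to $p$. If $0<s<\nu_p(n)$, then $\psi^{m/p^s}\bigwedge^{p^s}V$ descends to $\SU(n)/\mu_m$, and its index has valuation $s$ by \eqref{wedge}. If $0<s=\nu_p(n)$, the index of $\Ad$ has valuation $s$ for odd $p$, and $s+1$ for $p=2$. The last situation occurs exactly when $i$ is special.

(ii) For special $i$ there is a virtual representation $U_i$ of $G_i$ on which $C_i$ acts by its character of order two, with
$$\nu_2(\dim U_i)=1,\qquad \nu_2(\ind\, U_i)=\nu_2(d_i)-1 .$$
For $\PSp(n)$ and $\PSO(2n)$ take $U_i=V$. For $\SU(n)/\mu_m$, with $s=\nu_2(m)=\nu_2(n)$, take $U_i=\psi^{m/2^s}\bigwedge^{2^{s-1}}V$ and apply \eqref{wedge}.

If $\eps_i=\eps_j$, then $U_i\otimes U_j$ descends to $G'$. By \eqref{tensor}, $\Ch(G')$ contains a class $u_iq_i+u_jq_j$ with $\nu_2(u_i)=\nu_2(d_i)$ and $\nu_2(u_j)=\nu_2(d_j)$. Multiply it by the odd part of $d_id_j$. The coefficients become odd multiples of $d_i$ and $d_j$, and (i) finishes the proof.
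\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Lemma \ref{chern} gives (a)$\Rightarrow$(b). Lemmas \ref{reps} and \ref{reduce} give (c)$\Rightarrow$(a). Now assume (b). It passes to $G'$, so we may assume $G=G'$.

Call $x\in\Lambda\otimes\Q$ \emph{rigid} if the stabilizer $W_x=\{w\in W: wx-x\in\Lambda\}$ of $\exp x$ fixes no nonzero vector of $\ft$. In that case $\sum_{w\in W_x}(w-1)\ft=\ft$. So Lemma \ref{construct}(i) and (b) give
\begin{equation}\label{integral}
B(x,\lambda)=\sum_ik_i\langle x_i,\lambda_i\rangle\in\Z\qquad\text{for all rigid }x\text{ and all }\lambda\in\Lambda .
\end{equation}
We apply this to two families of points.

\medskip
\noindent\emph{Step 1: Vertices.} If $x$ lies on a wall of the alcove, then $W_x$ contains the corresponding reflection. So every vertex of the alcove is rigid. Take $x_i=\varpi_j/g_j$, with all other components zero. The projection of $\Lambda$ to $\ft_i$ is the lattice of $G_i/C_i$. Thus \eqref{integral} says that $k_i\varpi_j/g_j$ is a weight that is trivial on $C_i$.

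In particular $k_i$ is divisible by every comark. Outside the first, third and fifth rows of the table, $d_i$ is the least common multiple of the comarks. For $\SU(n)/\mu_m$ and $\PSp(n)$, the weight $\varpi_1$ has $g_1=1$ and has order $d_i$ on $C_i$. In the fifth row with $n\ge5$, the weight $\varpi_3$ has $g_3=2$ and has order two on $C_i$. Hence $d_i$ divides $k_i$ in all cases except possibly $\PSO(8)$.

\medskip
\noindent\emph{Step 2: Barycenters.} For a subgroup $K\subseteq C$, define $x^K\in\ft$ by
$$x^K_i=\frac1{|K_i|}\sum_{z\in K_i}v_z .$$
We claim that $x=x^K$ is rigid. Let $y$ be fixed by $W_x$. Then $y_i$ is parallel to every wall through $x_i$, and hence to the face with vertices $v_z$, $z\in K_i$. So $y_i=\sum_{z\in K_i}t_zv_z$ for unique numbers $t_z$ with sum zero. For $(z_i)\in K$, the affine map with linear part $(w_{z_i})$ and translation part $(v_{z_i})$ fixes $x$. Its translation part lies in $\Lambda$, so $(w_{z_i})\in W_x$. This element permutes the coefficients $t_z$ by translation by $z_i$. Therefore the $t_z$ are all equal, and $y=0$. This proves the claim.

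Suppose $G_i/C_i=\PSO(8)$. Then $x^C_i=\frac14(\varpi_1+\varpi_3+\varpi_4)$. Taking $\lambda$ to be the simple coroot $\alpha_1^\vee$ of $G_i$ in \eqref{integral} shows that $4$ divides $k_i$. We now have $d_i\mid k_i$ for all $i$.

\medskip
\noindent\emph{Step 3: Parity.} Subtracting the classes in Lemma \ref{reps}(i) affects neither (b) nor (c). So we may assume
$$q=\sum_{i\in I}d_iq_i$$
for some set $I$ of special indices. For $i\in I$, the form $\langle\cdot,\cdot\rangle$ induces a pairing $b_i:Z_i\times Z_i\to\Q/\Z$. It is non-degenerate: a generator pairs with itself to $(n-1)/n$, $n/2$ and $n/4$ in the three special cases. Let $\lambda\in\Lambda$ represent $\zeta=(\zeta_i)\in C$. Since $d_i=|C_i|$, we have
$$d_i\langle x_i^K,\lambda_i\rangle=[C_i:K_i]\; b_i\Big(\sum_{z\in K_i}z,\ \zeta_i\Big)\pmod\Z .$$
The sum of the elements of $K_i$ is killed by two. So the right side is zero when $[C_i:K_i]$ is even. When this index is odd, $K_i$ is cyclic of even order, and the sum is the element of order two in $Z_i$. Pairing with this element is the character of order two of $Z_i$. That character is nontrivial on $C_i$, because $C_i$ has odd index. So the right side is then $\eps_i(\zeta)$.

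The index $[C_i:K_i]$ is odd exactly when $\eps_i|_K\neq0$. Hence \eqref{integral} gives the following identity of characters of $C$, for every subgroup $K$:
$$\sum_{i\in I,\ \eps_i|_K\ne0}\eps_i=0 .$$
Fix a character $\eps$ of order two, and subtract the identity for $K=\ker\eps$ from the one for $K=C$. Only the terms with $\eps_i=\eps$ remain. So there is an even number of them, which proves (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{one}]
The level $2\,\mathrm{lcm}(d_i)\,q$ satisfies (c), so $N$ is finite. Let $\mathcal V$ be the set of critical values in the theorem. Lemma \ref{chern} and \eqref{decomp} show $N\mathcal V=0$. A connected sum of doubles of compression bodies is another such double, so $\mathcal V$ is closed under addition. It is therefore a subgroup of $\frac1N\Z/\Z$, of some order $N'$ dividing $N$. The level $N'q$ satisfies (b), so $N'q\in\Ch(G)$ and $N'=N$.

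For the corollary, apply the theorem to $\kappa\in\Ch(G)$. When $\det\rho_0$ is trivial, apply it to $\kappa/2=-c_2(\rho_0)$.
\end{proof}

\begin{remark}\label{genus}
Surfaces of arbitrarily large genus are needed. Let $C=(\Z/2)^r$ with $r\ge2$. Embed $C$ in the center of $\widetilde G=\SU(2)^{2^r-1}$ using all of its nontrivial characters, and put $G=\widetilde G/C$. Each nonzero element of $C$ has $2^{r-1}$ nontrivial coordinates, so $q=2\sum q_i$ is a level of $G$. The $\eps_i$ are distinct, so $N=2$ by Proposition \ref{key}.

Now let $\Sigma$ have genus $g$ with $2g+1<r$. The class of a $G$-bundle on $S^1\times\Sigma$ is a homomorphism $H_2(S^1\times\Sigma)=\Z^{2g+1}\to C$. Its image $K$ is a proper subgroup, and any flat connection on the bundle lifts to $\widetilde G/K$. Each nontrivial character of $K$ is the restriction of exactly $[C:K]$ of the $\eps_i$, an even number. So $q\in\Ch(\widetilde G/K)$, and all critical values on $S^1\times\Sigma$ vanish. For $r\geq4$ this includes the 3-torus.
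\end{remark}

\subsection{Proof of Theorem \ref{values}}

A flat connection on $S^1\times S^2$ lies on the trivial bundle and has invariant zero. By Section \ref{csfunction}, it remains to treat the bundle on $S^1\times\Sigma$ pulled back from a bundle of class $\delta$ on a surface of genus $g\ge1$.

Let $a$ be a flat connection on this bundle, with holonomy $(h,\rho)$. After conjugation, $h=\exp x$, where $x$ is the sum of a central vector and a point $x'$ of the closed fundamental alcove of $G'$. The bundle is trivial on each torus $S^1\times\gamma$, where $\gamma$ is a loop in $\Sigma$. This means that lifts of $h$ and $\rho(\gamma)$ to the universal cover of $G$ commute. The universal cover is the product of a vector group and a compact simply connected group, so the centralizer of any of its elements is connected. Hence $\rho$ takes values in $G_h^0$.

The flat $G_h^0$-bundle defined by $\rho$ is induced from a $T$-bundle, whose degree $\lambda$ represents $\delta$. By Lemma \ref{bordism}, $\CS_q(a)=B(x,\lambda)$. Each character of $G_h^0$ gives a flat line bundle on $\Sigma$, and so vanishes on $\lambda$. Therefore $\lambda$ lies in the real span of the coroots of $G_h^0$. In particular, $\delta$ is torsion. These coroots are the $\alpha^\vee$ with $\alpha(x)\in\Z$. Let $v$ be a vertex of the smallest face of the alcove containing $x'$. For each such $\alpha$, the hyperplane $\{\alpha=\alpha(x)\}$ supports the alcove at $x'$, so it contains $v$. Now \eqref{refl} gives $B(x-v,\lambda)=0$. Thus $\CS_q(a)=B(v,\lambda)\in\mathcal V_q(\delta)$.

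Conversely, let $v$ be a vertex and let $\lambda$ represent the torsion class $\delta$, so that $\lambda\in\ft'$. Put $h=\exp v$. Choose $\dim\ft'$ linearly independent roots that are integral on $v$, and let $w_1$ be the product of their reflections. Then $w_1$ has a representative in $G_h^0$, and $(w_1-1)\ft=\ft'$. Apply Lemma \ref{construct}(ii) with $w_2=\dots=w_g=1$. This gives a flat connection on the given bundle with invariant $B(v,\lambda)$. \qed

\subsection{Proof of Theorem \ref{converse}}

In this subsection the level is $c_2$ unless otherwise stated, and covers are connected. Let $S_0(Y)\subseteq S(Y)$ consist of the values at connections with finite holonomy group. Such a connection becomes trivial on a finite cover, so its invariant is rational. Taking direct sums shows that $S_0(Y)$ is closed under addition. Hence it is a subgroup of $\Q/\Z$.

\begin{lemma}\label{transfer}
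If $Y'$ is a finite cover of $Y$ and $H_1(Y';\Z)$ has an element of order $m$, then $1/m\in S_0(Y)$.
\end{lemma}

\begin{proof}
Let $\sigma\in H_1(Y';\Z)$ have order $m$. Choose flat line bundles $L$ and $M$ on $Y'$ with finite holonomy, such that $c_1(M)$ is Poincar\'e dual to $\sigma$ and $L$ has holonomy $e^{2\pi i/m}$ along $\sigma$. By the product formula for differential characters \cite[\S1]{CS}, the pair $(L,M)$ has invariant $\pm1/m$ at the level
$$c_1(L)c_1(M)=c_2(L\oplus L^{-1})+c_2(M\oplus M^{-1})-c_2\big(L\oplus M\oplus(L\otimes M)^{-1}\big).$$
So $1/m\in S_0(Y')$.

It remains to show $S_0(Y')\subseteq S_0(Y)$. Let $\pi:Y'\to Y$ be the covering, and let $a$ be a flat $\SU(n)$-connection on $Y'$ with finite holonomy. Adding a trivial line if necessary, assume $n$ is even. Every $\SU(n)$-bundle on $Y'$ is trivial, so there is an $\SU(n)$-connection $A$ on $[0,1]\times Y'$ joining the trivial connection to $a$. Consider its direct image $\pi_*A$ on $[0,1]\times Y$. The determinant of $\pi_*A$ is flat. At the first end, its holonomy is the $n$th power of the sign of a permutation representation, and so is trivial. Thus $\pi_*A$ is special unitary. Both of its ends are flat with finite holonomy, and its Chern-Weil integral equals that of $A$. By \eqref{stokes}, $\CS_{c_2}(a)$ is a difference of two elements of $S_0(Y)$.
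\end{proof}

We now produce torsion in finite covers, using standard consequences of geometrization \cite{AFW}. For closed graph manifolds this was asked about by Friedl and Herrmann \cite[Question 1.5]{FH}, who settled the virtually fibered case. A related construction in covers of graph manifolds appears in \cite[Lemma 5.5]{Reeb}. We give a direct argument for the statement we need.

\begin{proposition}\label{torsion}
Let $Y$ be a closed, oriented, prime 3-manifold.
\begin{itemize}
\item[(i)] Suppose $Y$ is not finitely covered by $S^3$ or by a product $S^1\times\Sigma$. Then for every $m\geq1$, some finite cover has an element of order $m$ in its first homology.
\item[(ii)] Suppose $Y$ is not $S^3$ or a product $S^1\times\Sigma$. Then some finite cover has nonzero torsion in its first homology.
\end{itemize}
\end{proposition}

\begin{proof}
(i) The manifold $Y$ is irreducible. Chu and Groves \cite[Theorem 1.1]{CG} show that if such a $Y$ is not a graph manifold, then every finite abelian group is a direct factor of the first homology of some finite cover. So assume $Y$ is a graph manifold.

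If $Y$ is Seifert fibered, it is finitely covered by a circle bundle over an oriented surface. By hypothesis the genus is positive and the Euler number $e$ is nonzero. Pulling back along an $m$-fold cover of the base gives torsion $\Z/me$. If $Y$ has Sol geometry, it is finitely covered by a torus bundle with Anosov monodromy $\varphi$. Choose $k\geq1$ with $\varphi^k\equiv1$ modulo $m$. The finite group $\mathrm{coker}(\varphi^k-1)$ surjects onto $(\Z/m)^2$, and is the torsion in the homology of the $k$-fold cyclic cover.

In the remaining case we may pass to a finite cover in which every JSJ piece is a product $S^1\times F_v$, with $F_v$ orientable of positive genus \cite[Lemma 2.1]{KL}. Passing to a cover induced from the dual graph, we may also assume this graph has no loops or multiple edges. Let $f_v$ be the class of the $S^1$ factor. If the edge $e$ joins $u$ to $v$, then $f_u$ and $f_v$ are independent in the homology of the corresponding torus $T_e$. Choose $b\ge1$ with $bH_1(T_e)\subseteq\Z f_u+\Z f_v$ for all edges.

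Fix a vertex $u$. For each neighbor $v$, the component $\partial_v$ of $\partial F_u$ facing $v$ satisfies
$$b\,\partial_v=r_vf_u+s_vf_v,\qquad r_v,s_v\in\Z,\quad s_v\ne0 .$$
Fix one neighbor $v_0$, and put $k=bs_{v_0}$ and $n=|k|m$.

Choose a non-separating simple closed curve $\gamma_v$ in the interior of each $F_v$. Let $Y'$ be the $n$-fold cyclic cover dual to the union of the tori $S^1\times\gamma_v$. Each piece lifts to a single piece $S^1\times F'_v$, with fiber class $f'_v$, and each $T_e$ has $n$ homeomorphic lifts. Put
$$\sigma=\sum_v(r_vf'_u+s_vf'_v)\in H_1(Y';\Z),$$
the sum being over the neighbors of $u$. Then $n\sigma=b[\partial F'_u]=0$, so $\sigma$ is torsion.

On each $H_1(T_e)$ define a homomorphism to $\Z$ by sending $f_{v_0}$ to $b$ and every other $f_v$ to $0$. It is integer-valued by the choice of $b$. Place its reduction modulo $n$ on each lift of $T_e$. On the boundary of $S^1\times F'_v$ these homomorphisms agree on $f'_v$. Their values on the components of $\partial F'_v$ add up to zero, since each value is repeated $n$ times. They therefore extend over every piece, and by Mayer-Vietoris to a homomorphism $\phi:H_1(Y';\Z)\to\Z/n$. The element $\phi(\sigma)=k$ has order $m$. So a multiple of $\sigma$ has order $m$.

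(ii) By (i), we may assume $Y$ is finitely covered by $S^3$ or by a product. If $\pi_1(Y)$ is finite, it is nontrivial by the Poincar\'e conjecture, and we take a cover with nontrivial cyclic fundamental group. Otherwise $Y$ is irreducible and Seifert fibered over an orbifold $O$ with $\chi(O)\le0$.

Suppose $O$ has no cone points. If $O$ is orientable, the Euler number is nonzero because $Y$ is not a product, and we argue as in (i). If $O$ is a connected sum of $k$ projective planes, then $b_1(Y)=k-1$ while $\dim H_1(Y;\Z/2)\ge k$. So $H_1(Y;\Z)$ has torsion.

Finally, suppose $O$ has a cone point. Take a finite regular cover of $O$ by an oriented surface. Its deck group contains a rotation of prime order $p$ about some point. The quotient by this rotation is an orientable orbifold covering $O$, with $k\ge1$ cone points, all of order $p$. If $k\le2$, its underlying surface has positive genus, since $\chi\le0$; we then pass to a three-fold cover of that surface. So we may assume $k\ge3$. Let $g$ be the genus. The corresponding cover $Y'$ of $Y$ has $b_1(Y')\le2g+1$. On the other hand, $\pi_1(Y')$ surjects onto the orbifold fundamental group, so $\dim H_1(Y';\Z/p)\ge2g+k-1\geq 2g+2$. Hence $H_1(Y';\Z)$ has torsion.
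\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
By additivity, $S(Y)$ is the sumset of the sets $S(Y_j)$ of the prime summands, each of which contains $0$. Lemma \ref{chern} shows $S(S^1\times\Sigma)=\{0\}$, and clearly $S(S^3)=\{0\}$. If $Y_j$ has a cover of degree $d$ of one of these forms, then $d\,S(Y_j)=\{0\}$, so $S(Y_j)$ is finite. If it has no such cover, then $S(Y_j)\supseteq\Q/\Z$ by Proposition \ref{torsion}(i) and Lemma \ref{transfer}. This proves (ii).

By \eqref{decomp}, $Y$ is the double of a compression body exactly when every $Y_j$ is $S^3$ or a product. In that case $S(Y)=\{0\}$. Otherwise some $S(Y_j)$ has a nonzero element, by Proposition \ref{torsion}(ii) and Lemma \ref{transfer}. This proves (i).
\end{proof}

\subsection{Unramified cohomology}

We now prove Corollary \ref{unram}. The idea is that critical values on $S^1\times\Sigma$ detect residues. The description of residues for finite groups that we use is that of Peyre \cite{Pe}. We trivialize Tate twists using $e^{2\pi i/n}$.

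For a smooth complex variety $X$ there is a natural exact sequence \cite[Theorem 1.1]{Ka}
\begin{equation}\label{kahn}
0\to \mathrm{CH}^2(X)\to H^4_\et(X,\Z(2))\to H^0(X,\mathcal H^3(\Q/\Z))\to0 .
\end{equation}
The last group is torsion. It consists of the classes in $H^3(\C(X),\Q/\Z)$ with no residue along any divisor of $X$. The torsion subgroup of $H^4_\et(X,\Z(2))$ is the image of $H^3(X;\Q/\Z)$, and the composite from $H^3(X;\Q/\Z)$ to the last group is restriction to the generic point. Reduction modulo all integers gives a map
$$\mathrm{cl}:H^4_\et(X,\Z(2))\to H^4(X;\Z)\otimes\widehat\Z .$$
It is the cycle map on $\mathrm{CH}^2(X)$, and up to sign it induces the Bockstein on $H^3(X;\Q/\Z)$.

Let $G$ be a maximal compact subgroup of $\mathbf G$. By the no-name lemma we are free to choose $V$. As in \cite{To}, choose it with an open subset $U$ on which $\mathbf G$ acts freely, with complement of codimension at least three, and with a smooth quotient variety $X=U/\mathbf G$. Then $X$ has the cohomology of $BG$ in degrees at most four. The cycle map $\mathrm{CH}^2(X)\otimes\Q\to H^4(BG;\Q)$ is an isomorphism \cite{EG}.

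Let $u\in H^3(\C(X),\Q/\Z)$ be unramified, and lift it to $\xi\in H^4_\et(X,\Z(2))$. A positive multiple of $\xi$ lies in $\mathrm{CH}^2(X)$. Since $H^4(BG;\Z)$ is free and $\widehat\Z/\Z$ is torsion-free, $q=\mathrm{cl}(\xi)$ lies in $H^4(BG;\Z)$.

\medskip
\noindent\emph{Claim: The level $q$ satisfies condition (b) of Proposition \ref{key}.}
\medskip

Let $a$ be a flat connection on $S^1\times\Sigma$ with finite holonomy $(h,\rho)$. Let $\Delta$ be the image of $\rho$ and $m$ the order of $h$. The holonomy factors through a homomorphism $\Gamma=\Z/m\times\Delta\to G$. Choose $U'$ for $\Gamma$ as $U$ was chosen for $\mathbf G$, and consider the dominant map $X'=(U\times U')/\Gamma\to X$. The group $\mathrm{CH}^2(X')$ is torsion because $\Gamma$ is finite. So the pullback of $\xi$ is torsion, and comes from a class
$$\eta\in H^3(X';\Q/\Z)=H^3(\Gamma;\Q/\Z).$$
The Bockstein of $\eta$ is $\pm q|_\Gamma$. It follows that
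$$\CS_q(a)=\pm\langle\eta,[S^1\times\Sigma]\rangle=\pm\langle\eta',\rho_*[\Sigma]\rangle,$$
where $\eta'\in H^2(\Delta;\Q/\Z)$ is the slant product of $\eta$ with the generator of $H_1(\Z/m)$.

The image of $\eta$ in $H^3(\C(X'),\Q/\Z)$ is the pullback of $u$, so it is unramified. By the no-name lemma, the same holds over the invariant field of any faithful representation of $\Gamma$. Take the sum of a faithful character of $\Z/m$, with coordinate $s$, and a faithful representation $V'$ of $\Delta$. The invariant field is $L(s^m)$, where $L=\C(V')^\Delta$. By the K\"unneth formula, the residue of $\eta$ at $s^m=0$ is, up to sign, the image of $\eta'$ in $H^2(L,\Q/\Z)=\mathrm{Br}(L)$. So this image is zero. But the maps
$$H^2(\Delta;\Q/\Z)=H^2(\Delta;\C^\times)\to H^2(\Delta;\C(V')^\times)\to\mathrm{Br}(L)$$
are injective. For the first, this is because $\C(V')^\times/\C^\times$ is a permutation module; for the second, it is Hilbert's Theorem 90. Hence $\eta'=0$, and the claim follows.

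\medskip

By Proposition \ref{key}, $q\in\Ch(G)$, so $q$ is the class of an algebraic cycle. Subtracting this cycle from $\xi$ does not change $u$, so we may assume $\mathrm{cl}(\xi)=0$. The cycle map is rationally injective, so $\xi$ is torsion and comes from $H^3(BG;\Q/\Z)$. This group is zero. Indeed, $BG$ is simply connected and $\pi_3(BG)=\pi_2(G)=0$, so $H_3(BG;\Z)=0$ by the Hurewicz theorem. Therefore $\xi=0$, and so $u=0$. \qed

\end{document}
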